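\documentclass[12pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[breaklinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\braket}[2]{\langle #1, #2 \rangle}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathsf{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A note on the quantum query complexity of\\ matrix product verification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buhrman and \v{S}palek \cite{BS06} showed that a quantum algorithm can decide
whether $AB=C$, for $n\times n$ matrices over a field, with $O(n^{5/3})$
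queries to their entries.  The best lower bound we know of is
$\Omega(n^{3/2})$.

We close this gap by showing that $\Omega(n^{5/3})$ queries are necessary over
every field.  The bound holds even for approximate degree.  We also determine
the complexity for every promised number of wrong entries and, up to a
logarithmic factor, for the product of an $m\times n$ and an $n\times m$ matrix.

The proof adapts the composition of dual witnesses used by Lee \cite{Lee09} to
show that sign degree is super-multiplicative.  We compose a dual witness for
element distinctness with a secret sharing scheme in which one share is stored
in the rows of $A$ and the other in the columns of $B$.
\end{abstract}

\section{Introduction}
Many quantum query algorithms descend from the quantum walk that Ambainis
designed for element distinctness \cite{Amb07}.  That walk makes $O(n^{2/3})$
queries, which is optimal by a theorem of Aaronson and Shi \cite{AS04}.
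Matching lower bounds for its descendants have been harder to find.  For
triangle finding, to take one case, the first superlinear lower bound is very
recent \cite{CGZ26}.

One of the earliest descendants is the algorithm for \emph{matrix product
verification}: given query access to the entries of $n\times n$ matrices
$A,B,C$ over a field, decide whether $AB=C$.  The randomized complexity of this
problem is $\Theta(n^2)$, attained by the algorithm of Freivalds \cite{Fre79}.
Ambainis et al.\ \cite{ABHKK02} found a quantum algorithm with $O(n^{7/4})$
queries, and Buhrman and \v{S}palek \cite{BS06} improved this to $O(n^{5/3})$.
To our knowledge the lower bound has since remained at $\Omega(n^{3/2})$ (see
\cite{BS06}), which is the cost of an $\OR$ of $n$ independent inner products.
The adversary method with nonnegative weights cannot do better: a wrong entry
is certified by $2n+1$ of the $3n^2$ variables, so the certificate barrier
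\cite{SS06} caps that method at $O(n^{3/2})$.

In this note we prove that the algorithm of Buhrman and \v{S}palek is optimal.
Their walk makes $n^{2/3}$ steps, each of which reads a row of $A$ and a column
of $B$, and this suggests a composition of element distinctness with an inner
function of complexity $n$.  Composition theorems, including the recent one for
approximate degree \cite{PP26}, do not apply as they stand.  They need the inner
functions to act on disjoint variables, whereas each row of $A$ takes part in
$n$ of the inner products.  We prove a composition lemma that allows for this
overlap.  Suppose that an $n\times n$ matrix $E(z)$ is built from a string $z$
so that its $(i,j)$ entry depends only on $z_i$ and $z_j$, and that
$f(z)=F(E(z))$.  Then, writing $\adeg$ for approximate degree,
\[
\adeg\bigl((A,B,C)\mapsto F(AB-C)\bigr)\ \ge\ \Omega(n)\cdot\adeg(f).
\]
If $E(z)$ records which pairs of symbols in $z$ are equal, and $F$ tests for the
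zero matrix, then $f$ is element distinctness and the right side is
$\Omega(n^{5/3})$.

The method comes from the composition lemma for sign degree of Lee
\cite{Lee09}, which was found independently by Sherstov \cite{She13}.  There a
dual witness $\psi$ for the outer function is turned into the dual witness
$\sum_z\psi(z)\mu_z$, where $\mu_z$ is a distribution on inputs whose inner
values spell out $z$, and a polynomial must spend large degree on a block before
it can sense the corresponding symbol.  We keep this formula and change the
distributions $\mu_z$.  The view of such distributions as secret sharing schemes
is due to Bogdanov et al.\ \cite{BIVW16}, and sharing a long secret with a
random linear code is standard \cite{CCGHV07}.  Belovs and Rosmanis \cite{BR14}
used a related idea, hiding overlapping certificates with orthogonal arrays, in
the adversary method.  What we add is that a matrix product can hold two such
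schemes at once, one along rows and one along columns.

\section{Preliminaries}
We write $[n]$ for $\{1,\ldots,n\}$, and logarithms are to base two.  For real
functions on a finite set, $\braket{p}{q}=\sum_x p(x)q(x)$ and
$\ell_1(p)=\sum_x|p(x)|$.

Let $\Sigma$ be a finite alphabet.  A function $P:\Sigma^N\to\R$ has
\emph{degree} at most $d$ if it is a sum of functions each depending on at most
$d$ coordinates.  Equivalently, it is a polynomial of degree at most $d$ in the
indicators of the events $u_i=a$, for $i\in[N]$ and $a\in\Sigma$.

\begin{definition}
Let $f$ be a total or partial function from $\Sigma^N$ to $\{-1,+1\}$, and let
$0\le\eps<1$.  Then $\deg_\eps(f)$ is the least degree of a function $P$ such
that $|P-f|\le\eps$ on the domain of $f$ and $|P|\le 1+\eps$ on all of
$\Sigma^N$.  The \emph{approximate degree} of $f$ is $\adeg(f)=\deg_{2/3}(f)$.
\end{definition}

Let $Q(f)$ be the quantum query complexity of $f$ with error $1/3$, where one
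query returns a whole symbol.  The acceptance probability of a $t$-query
algorithm has degree at most $2t$ \cite{BBCMW01,AS04}, so
\begin{equation}\label{eq:poly}
\adeg(f)\le 2Q(f).
\end{equation}
Fixing coordinates or shrinking the alphabet increases neither measure.  For
matrices over a finite field $\F$ the alphabet is $\F$.  Over an infinite field,
an upper bound is understood to hold for every finite alphabet
$\Sigma\subseteq\F$, and a lower bound for some finite alphabet, which may
depend on the dimensions.

Linear programming duality gives the usual certificate for a lower bound on
$\deg_\eps$.

\begin{lemma}\label{lem:dual}
Let $Z$ be a finite set, $f:Z^k\to\{-1,+1\}$ a total function, and
$0\le\eps<1$.  There is a function $\psi:Z^k\to\R$, called a dual witness, with
the following properties.
\begin{enumerate}
\item $\braket{f}{\psi}>\eps$.
\item $\ell_1(\psi)=1$.
\item $\braket{\psi}{q}=0$ whenever $q$ has degree less than $\deg_\eps(f)$.
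\end{enumerate}
\end{lemma}

We use two known lower bounds.  Let $\ED_k:[k]^k\to\{-1,+1\}$ take the value
$+1$ exactly on the strings whose symbols are all distinct.

\begin{theorem}[\cite{AS04,Amb05} and \cite{NS94}]\label{thm:known}
$\adeg(\ED_k)=\Omega(k^{2/3})$ and $\adeg(\OR_k)=\Omega(\sqrt k)$.
\end{theorem}

\section{Composition lemma}\label{sec:composition}
Fix a field $\F$.  We first describe the outer objects to which the lemma
applies, and the matrix that plays the part of the inner function.

\begin{definition}
A map $E:Z^k\to\F^{m\times m}$ is \emph{local} if there is a map
$\rho:[m]\to[k]$ such that, for all $i,j\in[m]$, the entry $E(z)_{ij}$ depends
only on $z_{\rho(i)}$ and $z_{\rho(j)}$.
\end{definition}

\begin{definition}
A matrix $H\in\F^{\ell\times m}$ is \emph{$s$-robust} if any $s$ or fewer of its
columns remain linearly independent after any $s$ or fewer rows are deleted.
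\end{definition}

We use robustness in the following form.  If $U\subseteq[\ell]$ and
$W\subseteq[m]$ have size at most $s$, then there is a row vector $x\in\F^\ell$
that vanishes on $U$ and gives $xH$ any prescribed values on $W$.

\begin{lemma}\label{lem:robust}
Let $\ell,m\ge1$, $M=\max\{\ell,m\}$ and $\lambda=\log(2M/\ell)$.  Over every
field there is an $s$-robust $\ell\times m$ matrix with
$s=\lfloor\ell/(32\lambda)\rfloor$.
\end{lemma}

\begin{proof}
Every matrix is $0$-robust, so assume $s\ge1$.  Choose the entries of $H$
independently and uniformly from $\{0,1\}$.  A vector in a $j$-dimensional
subspace of $\F^r$ is determined by its values on a suitable set of $j$
coordinates, so the subspace contains at most $2^j$ zero-one vectors.  Fix sets
$U$ of rows and $W$ of columns, each of size at most $s$, and reveal the columns
in $W$ one at a time.  They are dependent outside $U$ with probability at most
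$\sum_{j<s}2^{j-(\ell-s)}<2^{2s-\ell}$.  There are at most $(eM/s)^{2s}$ pairs
$(U,W)$, so $H$ fails to be $s$-robust with probability less than
$(2eM/s)^{2s}\,2^{-\ell}$.  As $x\log(2eM/x)$ is increasing on $(0,2M]$ and
$\lambda\ge1$,
\[
2s\log\frac{2eM}{s}
\le\frac{\ell}{16\lambda}\bigl(\lambda+\log(32e)+\log\lambda\bigr)
\le\frac{\ell}{16\lambda}(2\lambda+7)<\ell .
\]
The failure probability is therefore less than one.
\end{proof}

Let $F$ be a total or partial function from $\F^{m\times m}$ to $\{-1,+1\}$.
For finite $\Sigma\subseteq\F$, let $F_{n,\Sigma}(A,B,C)=F(AB-C)$, where
$A\in\Sigma^{m\times n}$, $B\in\Sigma^{n\times m}$ and $C\in\Sigma^{m\times m}$.

\begin{lemma}\label{lem:main}
Let $n\ge2$ and $\ell=\lfloor n/2\rfloor$, and suppose that there is an
$s$-robust matrix $H\in\F^{\ell\times m}$.  Let $Z$ be finite, let
$E:Z^k\to\F^{m\times m}$ be local, and suppose that $f(z)=F(E(z))$ is defined
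for every $z\in Z^k$.  Then for every $0\le\eps<1$ there is a finite
$\Sigma\subseteq\F$ such that
\[
\deg_\eps(F_{n,\Sigma})\ \ge\ \frac{s+1}{2}\,\deg_\eps(f).
\]
\end{lemma}

\begin{proof}
We only use inputs of the form
\[
A=\begin{pmatrix}X & H^\tr\end{pmatrix},\qquad
B=\begin{pmatrix}H\\ Y\end{pmatrix},
\]
with $X\in\F^{m\times\ell}$ and $Y\in\F^{\ell\times m}$.  If $n$ is odd, we
append a zero column to $A$ and a zero row to $B$.  The free variables are
$u=(X,Y,C)\in\F^N$, where $N=2m\ell+m^2$, and
\[
\pi(u):=AB-C=XH+H^\tr Y-C
\]
is a linear function of $u$.  Put $u_z=(0,0,-E(z))$, so that $\pi(u_z)=E(z)$.

We begin by showing that a small set of variables can sense only a few symbols
of $z$.

\medskip\noindent\textbf{Claim.}
\emph{For every $T\subseteq[N]$ there is a set $S(T)\subseteq[k]$ of size at
most $2|T|/(s+1)$ with the following property.  If $z$ and $z'$ agree on $S(T)$,
then there is $v\in\ker\pi$ such that $u_z+v$ and $u_{z'}$ agree on $T$.}
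\medskip

Split $T$ into the sets $T_X,T_Y,T_C$ of its positions in $X$, $Y$ and $C$.  Let
$I$ be the set of $i\in[m]$ such that $T_X$ or $T_C$ has more than $s$ positions
in row $i$.  Let $J$ be the set of $j\in[m]$ such that $T_Y$ or $T_C$ has more
than $s$ positions in column $j$.  Then
\[
(s+1)|I|\le|T_X|+|T_C|\quad\text{and}\quad(s+1)|J|\le|T_Y|+|T_C|,
\]
so $S(T)=\rho(I\cup J)$ has the required size.

Suppose that $z$ and $z'$ agree on $S(T)$.  By locality, $\Delta=E(z)-E(z')$
vanishes on $I\times J$.  Let $\Delta'$ be $\Delta$ with the rows in $I$
replaced by zero, and let $\Delta''=\Delta-\Delta'$.  Then $\Delta''$ vanishes
on the columns in $J$.

For $i\in I$ let row $i$ of $X$ be zero.  For $i\notin I$, both $T_X$ and $T_C$
have at most $s$ positions in row $i$.  By robustness we can choose row $i$ of
$X$ so that it vanishes on $T_X$ and $(XH)_{ij}=\Delta'_{ij}$ for all $j$ with
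$(i,j)\in T_C$.  The resulting $X$ vanishes on $T_X$, and $XH=\Delta'$ on $T_C$.
Column $j$ of $H^\tr Y$ is the transpose of $y_j^\tr H$, where $y_j$ is column
$j$ of $Y$.  So the same argument, applied to columns, gives a matrix $Y$ that
vanishes on $T_Y$ and has $H^\tr Y=\Delta''$ on $T_C$.

Now take $v=(X,\,Y,\,XH+H^\tr Y)\in\ker\pi$.  The vector $u_z+v$ is zero on
$T_X$ and $T_Y$, and on $T_C$ it equals $-E(z)+\Delta=-E(z')$.  This proves the
claim.

\medskip
Next we build the composed witness.  Let $d=\deg_\eps(f)$, let $\psi$ be given
by Lemma~\ref{lem:dual}, and put $\gamma=\braket{f}{\psi}-\eps>0$.  Let
$V\subseteq\ker\pi$ be a finite set containing a vector $v$ as in the claim for
every triple $(T,z,z')$ to which the claim applies.  Fix an integer
$b>4\cdot3^N/\gamma$, and let
\[
\eta=\sum_{v\in V}\xi_v\,v,
\]
where the $\xi_v$ are independent and uniform in $\{0,1,\ldots,b-1\}$.  Let
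$\Sigma$ consist of $0$, the entries of $H$, and all coordinates of the vectors
$u_z+\sum_{v\in V}c_v v$ with $z\in Z^k$ and $c_v\in\{0,1,\ldots,b\}$.  For any
$g:\Sigma^N\to\R$, $z\in Z^k$ and $v\in V$, averaging over $\xi_v$ gives a
telescoping sum, whence
\begin{equation}\label{eq:shift}
\bigl|\Exp\,g(u_z+v+\eta)-\Exp\,g(u_z+\eta)\bigr|\le\frac{2\|g\|_\infty}{b}.
\end{equation}
Let $\mu_z$ be the distribution of $u_z+\eta$ on $\Sigma^N$, and define
\[
h=\sum_{z\in Z^k}\psi(z)\,\mu_z .
\]

Suppose, for a contradiction, that $\deg_\eps(F_{n,\Sigma})<(s+1)d/2$.
Restricting an approximating polynomial to our inputs gives
$P:\Sigma^N\to[-2,2]$, of degree $D<(s+1)d/2$, that is within $\eps$ of
$F(\pi(u))$ wherever this is defined.

First we bound $\braket{h}{P}$ from below.  Since $\eta\in\ker\pi$, every $u$ in
the support of $\mu_z$ has $\pi(u)=E(z)$, and so $|P(u)-f(z)|\le\eps$.  As
$\ell_1(\psi)=1$,
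\begin{equation}\label{eq:corr}
\braket{h}{P}=\sum_z\psi(z)\,\Exp\,P(u_z+\eta)
\ \ge\ \braket{f}{\psi}-\eps=\gamma .
\end{equation}

Then we bound it from above.  For $R\subseteq[N]$, let $u^R$ be $u$ with the
coordinates outside $R$ set to zero, and put
\[
P_T(u)=\sum_{R\subseteq T}(-1)^{|T\setminus R|}P(u^R).
\]
M\"obius inversion gives $P=\sum_TP_T$.  The function $P_T$ depends only on the
coordinates in $T$, and $\sum_T\|P_T\|_\infty\le\sum_T2\cdot2^{|T|}=2\cdot3^N$.
The alternating sum annihilates every function that ignores some coordinate of
$T$, so $P_T=0$ when $|T|>D$.

Fix $T$ with $|T|\le D$, and let $q_T(z)=\Exp\,P_T(u_z+\eta)$.  If $z$ and $z'$
agree on $S(T)$, the claim gives $v\in V$ with
$q_T(z')=\Exp\,P_T(u_z+v+\eta)$.  By \eqref{eq:shift}, the values $q_T(z)$ and
$q_T(z')$ differ by at most $2\|P_T\|_\infty/b$.  Setting the symbols outside
$S(T)$ to a fixed value thus shows that $q_T$ is pointwise within
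$2\|P_T\|_\infty/b$ of a function of the symbols in $S(T)$ alone.  That function
is orthogonal to $\psi$, because $|S(T)|\le2D/(s+1)<d$.  Summing over $T$,
\[
|\braket{h}{P}|\le\sum_{|T|\le D}|\braket{\psi}{q_T}|
\le\frac{2}{b}\sum_T\|P_T\|_\infty\le\frac{4\cdot3^N}{b}<\gamma,
\]
which contradicts \eqref{eq:corr}.
\end{proof}

In positive characteristic we may take $b$ to be a multiple of the
characteristic.  The left side of \eqref{eq:shift} is then zero, and $h$ is
exactly orthogonal to every polynomial of degree less than $(s+1)d/2$.  The
error term is needed only in characteristic zero.

\section{Matrix product verification}
We now choose outer functions for Lemma~\ref{lem:main}.  Call a nonzero entry of
$AB-C$ a \emph{wrong entry}.  The matching upper bounds come from the following
theorem.

\begin{theorem}[Buhrman and \v{S}palek \cite{BS06}]\label{thm:bs}
There is a bounded-error quantum algorithm that decides whether $AB=C$, for
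$n\times n$ matrices over any field, in time $O(n^{5/3})$.  On inputs with
$w\ge1$ wrong entries its expected time is
$O\bigl(n^{5/3}/\min\{w,\sqrt n\}^{1/3}\bigr)$.
\end{theorem}

Our main result says that this is optimal.  The case $w=1$ below is the
verification problem with no promise.

\begin{theorem}\label{thm:main}
Let $\F$ be any field and $1\le w\le n^2$.  Consider the problem of deciding
whether $AB=C$ for $n\times n$ matrices over $\F$, under the promise that the
number of wrong entries is zero or at least $w$.  Its quantum query complexity
and its approximate degree are both
\[
\begin{cases}
\Theta(n^{5/3}/w^{1/3}) & \text{if } 1\le w\le\sqrt n,\\
\Theta(n^{3/2}) & \text{if } \sqrt n\le w\le n,\\
\Theta(n^2/\sqrt w) & \text{if } n\le w\le n^2.
\end{cases}
\]
In particular, matrix product verification has quantum query complexity
$\Theta(n^{5/3})$.
\end{theorem}

\begin{proof}
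By \eqref{eq:poly} it suffices to bound the approximate degree from below and
the query complexity from above.  We may assume that $n$ is large.

Let $F$ be $+1$ on the zero matrix, $-1$ on matrices with at least $w$ nonzero
entries, and undefined elsewhere.  For $m=n$ and $\ell=\lfloor n/2\rfloor$,
Lemma~\ref{lem:robust} has $\lambda\le\log6$ and gives $s+1=\Omega(n)$.  By
Lemma~\ref{lem:main}, the approximate degree of our problem is therefore
$\Omega(n)\cdot\adeg(F\circ E)$ for every local $E$ that takes values in the
domain of $F$.  Given an integer $t\in[n]$, put $k=\lfloor n/t\rfloor\ge n/(2t)$
and $\rho(i)=\min\{\lceil i/t\rceil,k\}$.  Each element of $[k]$ has at least
$t$ preimages under $\rho$.

If $w\le\sqrt n$, take $t=\lceil\sqrt w\,\rceil$, and for $z\in[k]^k$ let
\[
E(z)_{ij}=\begin{cases}
1 & \text{if } \rho(i)\ne\rho(j) \text{ and } z_{\rho(i)}=z_{\rho(j)},\\
0 & \text{otherwise.}
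\end{cases}
\]
This map is local.  The matrix $E(z)$ is zero when the symbols of $z$ are
distinct, and otherwise it has at least $t^2\ge w$ nonzero entries.  Hence
$F\circ E=\ED_k$, and Theorem~\ref{thm:known} gives the lower bound
$\Omega(nk^{2/3})=\Omega(n^{5/3}/w^{1/3})$.

If $w\ge\sqrt n$, take $t=\lceil w/n\rceil$, and for $z\in\{0,1\}^k$ let
$E(z)_{ij}=z_{\rho(i)}$.  For $z\ne0$ this matrix has at least $tn\ge w$ nonzero
entries, so $F\circ E$ is $\OR_k$.  The resulting bound $\Omega(n\sqrt k)$ is
$\Omega(n^{3/2})$ for $w\le n$ and $\Omega(n^2/\sqrt w)$ for $w\ge n$.

For the upper bounds with $w\le n$, run the algorithm of Theorem~\ref{thm:bs}
for a large constant times the stated expected time, and answer ``equal'' if it
has not stopped.  By Markov's inequality this adds an arbitrarily small constant
to the error, which a majority vote over a few runs makes up for.  For $w\ge n$,
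use Grover search for a wrong entry.  This tests $O(n/\sqrt w)$ entries at a cost
of $O(n)$ queries each.
\end{proof}

The factor gained in Lemma~\ref{lem:main} is essentially the inner dimension,
even when this is much smaller than the outer one.

\begin{theorem}\label{thm:rect}
Let $m,n\ge2$.  Over any field, deciding whether $AB=C$ for
$A\in\F^{m\times n}$, $B\in\F^{n\times m}$ and $C\in\F^{m\times m}$ has quantum
query complexity and approximate degree
\[
\Omega\!\left(\frac{n\,m^{2/3}}{\log(2+m/n)}+m\right)
\qquad\text{and}\qquad O\bigl(n\,m^{2/3}+m\log m\bigr).
\]
If $|\F|\ge m+n$, the lower bound holds without the logarithm.
\end{theorem}

\begin{proof}
Let $F$ test for the zero matrix.  For $z\in[m]^m$, let $E(z)_{ij}$ be $1$ if
$i\ne j$ and $z_i=z_j$, and $0$ otherwise.  Then $F\circ E=\ED_m$, and
Lemma~\ref{lem:main} gives the bound $\Omega((s+1)m^{2/3})$.  By
Lemma~\ref{lem:robust} we can take $s+1=\Omega(n/\log(2+m/n))$.  If
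$|\F|\ge m+n$, let $H$ instead be an $\ell\times m$ Cauchy matrix.  All its
square submatrices are nonsingular, so it is $\lfloor\ell/2\rfloor$-robust.  The
term $\Omega(m)$ comes from fixing $A=B=0$, which leaves an $\OR$ of the $m^2$
entries of $C$.

The upper bound is the usual walk, run in the framework of Magniez et al.\
\cite{MNRS11}.  A walk with setup, update and checking costs $\mathsf S$,
$\mathsf U$, $\mathsf C$, spectral gap $\delta$, and a fraction at least $\beta$
of marked states can be searched with
$O(\mathsf S+\beta^{-1/2}(\delta^{-1/2}\mathsf U+\mathsf C))$ queries.  Store
$r$ rows of $A$ and $r$ columns of $B$, replace one of each in a step, and mark a
state if the corresponding $r\times r$ block has a wrong entry.  Then
$\mathsf S=O(rn)$, $\mathsf U=O(n)$ and $\delta=\Omega(1/r)$, and we can take
$\beta=(r/m)^2$.  Grover search over the block of $C$, with error polynomially
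small in $m$, gives $\mathsf C=O(r\log m)$.  Take $r=\lceil m^{2/3}\rceil$.
\end{proof}

Block matrices carry the square case over to several related tests.

\begin{corollary}
For $n\times n$ matrices $K,L$ over any field, each of the tests $KL=I$, $KL=0$
and $KL=LK$ has quantum query complexity $\Theta(n^{5/3})$.
\end{corollary}

\begin{proof}
The upper bounds follow from Theorem~\ref{thm:rect}, since $KL-LK$ is the
product of an $n\times2n$ matrix and a $2n\times n$ matrix.  For the lower bounds
we reduce from Theorem~\ref{thm:main} with $w=1$.  The product
\[
\begin{pmatrix}I&A&0\\0&I&B\\0&0&I\end{pmatrix}
\begin{pmatrix}I&-A&C\\0&I&-B\\0&0&I\end{pmatrix}
\]
is the identity exactly when $AB=C$.  For the other two tests take
\[
K=\begin{pmatrix}0&A&I&0\\0&0&0&0\\0&0&0&0\\0&0&0&0\end{pmatrix},\qquad
L=\begin{pmatrix}0&0&0&0\\0&0&0&B\\0&0&0&-C\\0&0&0&0\end{pmatrix}.
\]
Then $LK=0$, and $KL$ is zero apart from its top right block $AB-C$.  Other
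dimensions are reached by padding with an identity block in the first case and
with zeros in the second.
\end{proof}

\section{Conclusion}
The exponent $5/3$ is the sum of the two costs visible in the algorithm:
$n^{2/3}$ to bring the right row and column together, and $n$ to read each of
them.  Composing dual witnesses shows that neither cost can be traded against
the other.

Two variants lie outside our proof.  In characteristic zero the hard instances
have rational entries, so after clearing denominators
Theorem~\ref{thm:main} applies to integer matrices.  These integers are very
large, however, and we do not know whether $\Omega(n^{5/3})$ queries are needed
when $A$ and $B$ are zero-one matrices multiplied over the integers.
Verification over the Boolean semiring \cite{CKK12} is a different problem, for
which $O(n^{3/2})$ queries suffice.  Our secret sharing relies on cancellation,
and says nothing about that case.

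\end{document}
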